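\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Quantum fluctuations of Eisenstein series}
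\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the quantum fluctuations of Eisenstein series on $\PSL_2(\mathbb Z)\backslash\mathbb H$. For every smooth, rapidly decaying observable that is not cuspidal, the error term in quantum unique ergodicity typically has exact order
$t^{-1/2}(\log t)^{\sqrt2-1}(\log\log t)^{-3/(2\sqrt2)}$.
Every limiting distribution has infinite variance. Hence no normalization makes the fluctuations Gaussian. The results are unconditional.
\end{abstract}

\keywords{Quantum fluctuations, Eisenstein series, Riemann zeta function, multiplicative chaos}

\maketitle

\section{Introduction}

Feingold--Peres \cite{FP} and Eckhardt et al.\ \cite{EFK} made two predictions for the matrix coefficients of an observable in a generic chaotic system. Their variance should be governed by the classical variance, and their fluctuations should be Gaussian. On the modular surface the first prediction is known, up to arithmetic factors, for cusp forms and for Eisenstein series. This paper concerns the second. We show that it fails for the continuous spectrum under every normalization, and we find the true size of the fluctuations.

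Let $\X=\PSL_2(\mathbb Z)\backslash\mathbb H$, with measure $\mathrm d\mu=y^{-2}\dd x\dd y$. Let $E(z,s)$ be the Eisenstein series, and let $\{\phi_j\}$ be an orthonormal basis of Hecke--Maass cusp forms with spectral parameters $t_j$. By an \emph{observable} we mean a smooth function $\psi:\X\to\R$ such that $\Delta^j\psi\ll_{j,A}y^{-A}$ in the cusp for all $j,A\ge0$. It is \emph{cuspidal} if $\int_0^1\psi(x+iy)\dd x=0$ for all $y>0$. Put
\[
 \mu_t(\psi)=\int_\X\psi(z)\,|E(z,\tfrac12+it)|^2\dd\mu(z).
\]
Luo--Sarnak \cite{LS95} proved that $\mu_t(\psi)=(\frac6\pi\int\psi\dd\mu+o(1))\log t$. The full main term is
\[
 M_t(\psi)=\int_\X\psi(z)\Big(\frac{12}{\pi}\Re\frac{\xi'}{\xi}(1+2it)+2E^*(z)\Big)\dd\mu(z),
\]
where $\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)$ and $E^*(z)$ is the constant term in the Laurent expansion of $E(z,s)$ at $s=1$. If $\psi$ has mean zero, then $M_t(\psi)$ does not depend on $t$. If $\psi$ is cuspidal, it vanishes.

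Huang \cite{Huang} computed the quantum variance. For an even Hecke--Maass cusp form $\phi$ he proved
\begin{equation}\label{eq:huang}
 \frac1T\int_T^{2T}|\mu_t(\phi)|^2\dd t=\big(C(\phi)L(\tfrac12,\phi)^2V(\phi)+o(1)\big)\frac{\log T}{T},
\end{equation}
where $V(\phi)$ is the classical variance and $C(\phi)$ is an arithmetic constant. This suggests fluctuations of size $t^{-1/2}(\log t)^{1/2}$.

Write $\PP_T$ and $\E_T$ for probability and expectation when $t$ is uniform in $[T,2T]$, and set
\[
 Z_T(t)=\frac{\mu_t(\psi)-M_t(\psi)}{T^{-1/2}(\log T)^{\sqrt2-1}(\log\log T)^{-3/(2\sqrt2)}}.
\]
The following is the main theorem.

\begin{theorem}\label{thm:main}
Let $\psi$ be an observable that is not cuspidal, and let $T\to\infty$.
\begin{enumerate}
\item[(i)] For every $0<q<\sqrt2$ we have $\E_T|Z_T|^q\asymp_{\psi,q}1$.
\item[(ii)] For every $\varepsilon>0$ there is $c>0$ such that $\PP_T(c\le|Z_T|\le1/c)\ge1-\varepsilon$ for all large $T$.
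\item[(iii)] If $\nu$ is a weak limit of the laws of $Z_T$ along a sequence $T\to\infty$, then $\int|y|^q\dd\nu(y)=\infty$ for every $q>\sqrt2$.
\end{enumerate}
\end{theorem}

Thus limit laws exist along subsequences. Each has no atom at $0$, and its moments become infinite at the exponent $\sqrt2$. For the Gaussian prediction we obtain the following.

\begin{theorem}\label{thm:gauss}
Let $\psi$ be an observable.
\begin{enumerate}
\item[(a)] If $\psi$ is not cuspidal, there are no sequences $T_n\to\infty$, $a_n\in\R$ and $b_n>0$ for which $(\mu_t(\psi)-M_t(\psi)-a_n)/b_n$ converges in law, under $\PP_{T_n}$, to a standard Gaussian.
\item[(b)] If $\psi$ is cuspidal, then $\E_T|\mu_t(\psi)|\ll_\psi T^{-1/2}(\log T)^{0.41}$.
\end{enumerate}
In both cases $(T/\log T)^{1/2}(\mu_t(\psi)-M_t(\psi))\to0$ in probability.
\end{theorem}

\begin{remark}
For a single Hecke--Maass form $\phi$, the coefficient $\mu_t(\phi)$ is essentially a value of $L(s,\phi)$ on the critical line. One then expects from Selberg's central limit theorem that \eqref{eq:huang} is dominated by rare $t$, and we have not optimized the exponent in (b). For a non-cuspidal observable the relevant Dirichlet series is not an Euler product, and the fluctuations are larger, since $\sqrt2-1>0.41$.
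\end{remark}

\begin{remark}
We do not prove that the limit law is unique. By analogy with \cite{MRV}, we expect a scale mixture of stable laws of index $\sqrt2$.
\end{remark}

\medskip

For cusp forms, the quantum variance was computed by Luo--Sarnak \cite{LS04}, Zhao \cite{Zhao} and Sarnak--Zhao \cite{SZ}, and on quaternion algebras by Nelson \cite{Nelson}. For the cat map, Kurlberg--Rudnick \cite{KR} computed the second and fourth moments and conjectured a non-Gaussian law on the scale of the variance. In our setting the second moment does not detect the correct scale. As far as we know, the typical size of the fluctuations has not been determined before for general observables on any hyperbolic surface of finite area.

\medskip

The exponents arise as follows. The Rankin--Selberg method reduces the problem to
\begin{equation}\label{eq:G}
 \cG(t)=\int_\R\zeta(\tfrac12+it+i\tau)\,\zeta(\tfrac12+it-i\tau)\,w(\tau)\dd\tau,
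\end{equation}
where $w$ depends on $\psi$. As a function of $\tau$, the logarithm of the modulus of the product of zeta values behaves like a log-correlated field of variance $\log\log T$. The highest peaks of the product should therefore have height $(\log T)^{\sqrt2}(\log\log T)^{-3/(2\sqrt2)}$ and width $1/\log T$. A few such peaks dominate the integral, while the rest cancels. This is the freezing phenomenon, which was predicted for the zeta function by Fyodorov--Hiary--Keating \cite{FHK} and established for Gaussian fields by Madaule--Rhodes--Vargas \cite{MRV}. For related results see \cite{ABR} on the local maximum of $\zeta$, and \cite{Harper1,Hamdan,HKK} on random multiplicative functions.

The main task is to pass between $\cG$ and its random model while losing only constant factors. As in Harper's upper bound for character and zeta sums \cite{Harper2}, we condition on small primes. However, we must take primes as large as a power of $T$, and we also need lower bounds with probability close to one. In \S\ref{sec:comp} we add a little noise to each prime and show that any function of the primes then has a short polynomial approximation in a weighted norm. This supplies both the conditioning and a mollifier for $\cG$. The use of low degree approximation and noise is inspired by work on pseudorandomness \cite{Braverman,KM}. The random model is studied in \S\ref{sec:model} and Appendix~\ref{app}. The upper bounds are proved in \S\ref{sec:upper}, and the lower bounds and the theorems in \S\ref{sec:lower}.

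\section{Preliminaries}

\subsection{Notation and mean values}

Implied constants may depend on $\psi$ and on fixed exponents. Put $\Lambda=\log T$ and
\[
 m(\ell)=\ell^{\sqrt2-1}\big(\log(2+\ell)\big)^{-3/(2\sqrt2)}.
\]
For $1/3\le\ell_1\le\ell_2$ we have
\begin{equation}\label{eq:m}
 (\ell_2/\ell_1)^{2/5}\ll m(\ell_2)/m(\ell_1)\le(\ell_2/\ell_1)^{1/2}.
\end{equation}

Let $z=(z_p)$ be independent random variables, uniform on the unit circle and indexed by the primes. Extend them multiplicatively to $z(r)$ for positive rationals $r$. The symbols $\PP$, $\E$ and $\|\cdot\|_q$ refer to $z$, while $\|\cdot\|_{q,T}$ is the norm in $L^q(\PP_T)$. For $k\ge0$ let $\cP_k=\{p:e^{k-1}<\log p\le e^k\}$, so that $\sum_{p\in\cP_k}1/p\ll1$. Let $\cF_k$ be the $\sigma$-algebra generated by the $z_p$ with $\log p\le e^k$.

A \emph{polynomial of height $H$} is a linear combination of the $z(n/n')$ with $nn'\le H$. A \emph{Dirichlet polynomial of length $N$} is a linear combination of the $z(n)$ with $n\le N$. We regard these as functions of $t$ by putting $z_p=p^{-it}$. If $U$ is a linear combination of the $z(n/n')$ with $n\le NH$ and $n'\le H$, its frequencies are separated by $1/(NH^2)$. So by Montgomery--Vaughan \cite{MoV},
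\begin{equation}\label{eq:MV}
 \E_T|U|^2=\big(1+O(NH^2/T)\big)\,\E|U|^2 .
\end{equation}
For $U=\sum c_nz(n)$ and every integer $l\ge1$, we have by \cite[Lemma 3]{BBSSZ}
\begin{equation}\label{eq:HL}
 \sum_n\frac{|c_n|^2}{d_l(n)}\le\|U\|_{2/l}^2,\qquad \|U\|_{2l}^2\le\sum_n|c_n|^2d_l(n),
\end{equation}
where $d_l$ is the $l$-fold divisor function.

We use the following observation twice. Suppose that $\E|U|\le C$, that $0<q\le1/2$, and that $C^q\le1+\varepsilon$. By H\"older's inequality, $\E|U|^q\le c^q+C^q\,\PP(|U|\ge c)^{1-q}$ for every $c>0$. Hence
\begin{equation}\label{eq:smallq}
 \E|U|^q\ge1-O(\varepsilon)\quad\Longrightarrow\quad\PP(|U|<\varepsilon^{1/q})\ll\varepsilon .
\end{equation}

\subsection{The Rankin--Selberg method}

We define $\cG$ by \eqref{eq:G}, with
\[
 w(\tau)=\frac1{4\pi}\,\frac{\xi(\frac12+i\tau)^2}{\xi(1+2i\tau)\xi(1-2i\tau)}\int_\X\psi(z)\,\xi(1+2i\tau)E(z,\tfrac12+i\tau)\dd\mu(z).
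\]
By the functional equations, $w$ is real, even and real analytic, and it has a zero of order at least two at $0$. It vanishes identically if and only if $\psi$ is cuspidal. Moving powers of $\Delta$ onto $\psi$, and using Cauchy's formula in the zero-free region of $\zeta$, we get
\begin{equation}\label{eq:w}
 w(\tau)\ll_A\tau^2(1+|\tau|)^{-A},\qquad w'(\tau)\ll_A|\tau|(1+|\tau|)^{-A}.
\end{equation}

\begin{lemma}\label{lem:RS}
For $t\in[T,2T]$ we have
\[
 \sqrt T\,\big(\mu_t(\psi)-M_t(\psi)\big)=\varrho(t)\big(\cG(2t)+R(t)\big),
\]
where $|\varrho(t)|\asymp|\zeta(1+2it)|^{-2}$ and, for every $A$,
\[
 R(t)\ll_A1+\sum_{t_j\le T^{1/100}}t_j^{-A}\,|L(\tfrac12+2it,\phi_j)|.
\]
\end{lemma}

\begin{proof}
We use the regularized Plancherel formula \cite{Zagier}, \cite[\S4.3]{MiV}. Let $s_1=\frac12+it$ and $s_2=\frac12-it+\varepsilon$. The constant term of $E(z,s)$ is $y^s+c(s)y^{1-s}$, with $c(s)=\xi(2-2s)/\xi(2s)$. So the product of the constant terms at $s_1$ and $s_2$ is a combination of four powers of $y$. Subtract the corresponding four Eisenstein series from $E(z,s_1)E(z,s_2)$. The difference lies in $L^2(\X)$, is orthogonal to the constants, and has the regularized triple products as its spectral coefficients. As $\varepsilon\to0$,
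\[
 E(z,1+\varepsilon)+c(s_1)c(s_2)E(z,1-\varepsilon)\to2E^*(z)-\frac3\pi\frac{c'}{c}(s_1).
\]
Pairing with $\psi$, we obtain
\begin{multline*}
 \mu_t(\psi)=M_t(\psi)+2\Re\Big(c(\tfrac12-it)\int_\X\psi(z)E(z,1+2it)\dd\mu(z)\Big)+\sum_j\langle\psi,\phi_j\rangle\mu_t(\phi_j)\\
 +\int_\R\frac{\xi(\frac12+2it+i\tau)\,\xi(\frac12+2it-i\tau)}{|\xi(1+2it)|^2}\,w(\tau)\dd\tau .
\end{multline*}
The second term on the right is $O(T^{-A})$. Since $\langle\psi,\phi_j\rangle\ll t_j^{-A}$, and by \eqref{eq:w}, the same holds for the contributions of $t_j>T^{1/100}$ and $|\tau|>T^{1/100}$. For the remaining $\tau$, Stirling's formula shows that the gamma factors equal $\gamma(t)(1+O((1+\tau^2)/T))$, where $|\gamma(t)|\asymp T^{-1/2}$. The error contributes $O(1)$ to $R(t)$ by the convexity bound. Finally, the formula for $\mu_t(\phi_j)$ in \cite[\S3]{Huang} gives
\[
 \mu_t(\phi_j)\ll t_j^{O(1)}\,T^{-1/2}\,|L(\tfrac12+2it,\phi_j)|\,|\zeta(1+2it)|^{-2}.\qedhere
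\]
\end{proof}

\subsection{The approximate functional equation}

Put
\[
 \lambda_\tau(n)=\sum_{n_1n_2=n}(n_1/n_2)^{i\tau},\qquad a(n)=\int_\R\lambda_\tau(n)w(\tau)\dd\tau .
\]
Fix a smooth $\chi:\R\to[0,1]$ with $\chi(y)=0$ for $y\le1/4$ and $\chi(y)=1$ for $y\ge1/2$. Let $J=\lfloor\frac15\log\Lambda\rfloor$ and $\chi_j(u)=\chi(e^j(1-u/\Lambda))$. Define
\[
 D_w=\sum_n\frac{a(n)z(n)}{\sqrt n}\chi_J(\log n),\qquad D_\phi=\sum_n\frac{\lambda_\phi(n)z(n)}{\sqrt n}\chi_J(\log n),
\]
where $\phi$ is a Hecke--Maass cusp form with Hecke eigenvalues $\lambda_\phi(n)$.

\begin{lemma}\label{lem:AFE}
We have $\E_T|D_w|^2\ll\Lambda\log^3\Lambda$. For $1\le q\le2$ and $t_\phi\le T^{1/100}$,
\[
 \|\cG\|_{q,T}\ll\|D_w\|_{q,T}+\Lambda^{0.41},\qquad
 \|L(\tfrac12+it,\phi)\|_{q,T}\ll\|D_\phi\|_{q,T}+t_\phi\Lambda^{0.41}.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:dyadic}
 \sum_{N<n\le2N}\frac{a(n)^2}{n}\ll\log^3\Lambda\qquad(N\le T^2).
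\end{equation}
We use Ramanujan's identity
\begin{equation}\label{eq:ram}
 \sum_n\frac{\lambda_\tau(n)\lambda_{\tau'}(n)}{n^{1+s}}=\frac{\prod_{\pm,\pm}\zeta(1+s\pm i\tau\pm i\tau')}{\zeta(2+2s)}.
\end{equation}
Majorize the sum in \eqref{eq:dyadic} by a smooth sum, and apply Mellin inversion on the line $s=1/\Lambda+iv$. By \eqref{eq:w} the sum is
\[
 \ll\iiint\frac{|\tau|\,(1+|v|+|\tau|+|\tau'|)^{-10}}{\prod_{\pm,\pm}(\Lambda^{-1}+|v\pm\tau\pm\tau'|)}\dd v\dd\tau\dd\tau'.
\]
The largest of the four linear forms is at least $|\tau|$ in absolute value, and any three of them are linearly independent. This proves \eqref{eq:dyadic}, and the first claim follows from \eqref{eq:MV}.

For $|\tau|\le T^{1/100}$, the approximate functional equation \cite[\S5.2]{IK} and Stirling's formula give
\[
 \zeta(\tfrac12+it+i\tau)\zeta(\tfrac12+it-i\tau)=\Sigma+\epsilon(t)\overline\Sigma+O(T^{-1/3}),\qquad
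 \Sigma=\sum_{n\le T^2}\frac{\lambda_\tau(n)}{n^{1/2+it}}V\Big(\frac nt\Big).
\]
Here $|\epsilon(t)|=1$, and $\epsilon$ and $V$ do not depend on $\tau$. The function $V$ is smooth, $V$ and $V'$ decay rapidly, and $|V(y)-1|+|yV'(y)|\ll y^{1/4}$. Integrate against $w$, and replace $V(n/t)$ by $\chi_J(\log n)$. Note that $\chi_J(\log n)=1$ for $\log(T/n)\ge e\Lambda^{4/5}$. We remove the dependence of $V(n/t)$ on $t$ by the fundamental theorem of calculus. Then the mean value theorem and \eqref{eq:dyadic} show that the replacement error has mean square $O(\Lambda^{4/5}\log^3\Lambda)$.

The proof for $L(s,\phi)$ is the same, with the Rankin--Selberg bound $\sum_{N<n\le2N}\lambda_\phi(n)^2/n\ll t_\phi$ in place of \eqref{eq:dyadic}.
\end{proof}

\section{Comparison with the random model}\label{sec:comp}

Fix $A\ge1$. Constants in this section may depend on $A$, but not on the integer $K\ge0$. A \emph{weight} is a positive $\cF_K$-measurable function $\omega$ such that
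\[
 |\log\omega(z)-\log\omega(z')|\le A\sum_p\frac{|z_p-z_p'|}{\sqrt p}\qquad\text{for all }z,z'.
\]
Positive multiples, sums, suprema and $L^q$-means of weights are weights. An $\cF_K$-measurable function $\Phi$ is \emph{dominated} by $\omega$ if $\|\Phi/\omega\|_r\le e^{Ar}$ for all $r\ge1$.

For $0<s\le1$ and $0\le k\le K$ put $s_k=s(K-k+2)^{-2}$. Let $U_s$ be the operator that acts on each variable $z_p$ with $p\in\cP_k$, $k\le K$, by the Poisson kernel of radius $e^{-s_k}$. It multiplies $z_p^n$ by $e^{-s_k|n|}$. Equivalently, $U_sf(z)=\E[f(z')\mid z]$ for a noisy copy $z'$ of $z$. The pairs $(z_p,z_p')$ are independent, each is exchangeable, and $\E|z_p-z_p'|^2\le2s_k$ for $p\in\cP_k$.

\subsection{Weighted approximation}

\begin{lemma}\label{lem:swap}
Suppose that the pairs $(z_p,z_p')$ are independent and that each is exchangeable. Let $\sigma=\sum_{\log p\le e^K}\E|z_p-z_p'|^2/p$. Then every weight satisfies
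\[
 \|\omega(z)/\omega(z')\|_r\le\exp\big(Cr(\sigma+\log2r)\big)\qquad(r\ge1).
\]
\end{lemma}

\begin{proof}
Condition on the unordered pairs $\{z_p,z_p'\}$. Their orders are then independent fair coins. The variable $\log\omega(z)-\log\omega(z')$ has conditional mean zero, and the coin at $p$ changes it by at most $2A|z_p-z_p'|/\sqrt p$. By the bounded differences inequality,
\[
 \E\big(\omega(z)/\omega(z')\big)^r\le\prod_p\E\exp\big(A^2r^2|z_p-z_p'|^2/(2p)\big).
\]
For $p\le r^2$ use $|z_p-z_p'|\le2$. For $p>r^2$ the exponent is bounded, so the factor is at most $1+Cr^2\,\E|z_p-z_p'|^2/p$.
\end{proof}

For the noisy copy we have $\sigma\ll1$. So if $\Phi$ is dominated by $\omega$, then
\begin{equation}\label{eq:cross}
 \|\Phi(z)/\omega(z')\|_r\ll_r1,\quad\text{uniformly in $s$ and $K$.}
\end{equation}

\begin{lemma}\label{lem:approx}
Let $\omega$ be a weight, let $f$ be $\cF_K$-measurable with $|f|\le1/\omega$, and let $B\ge1$. There is a polynomial $h$ of height $\exp(CBs^{-3}e^K)$, involving only variables on which $f$ depends, such that
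\[
 \|(U_sf-h)\Phi\|_2\le e^{-B}
\]
for every $\Phi$ dominated by $\omega$.
\end{lemma}

\begin{proof}
Put $j=j(k)=K-k+2$ and $n_k=C_0Bj^6s^{-3}$, with $C_0$ large. Let $\Pi_k$ be the projection onto the span of the characters $\prod z_p^{e_p}$ with $\sum_{p\in\cP_k}|e_p|\le n_k$. Take $h=\Pi_0\cdots\Pi_KU_sf$. The logarithm of its height is at most $\sum_kn_ke^k\ll Bs^{-3}e^K$. We have
\[
 U_sf-h=\sum_{k=0}^Kf_k,\qquad f_k=(1-\Pi_k)\Pi_{k+1}\cdots\Pi_KU_sf .
\]

Fix $k$. Write $z=(x,y)$, where $x$ consists of the blocks below $k$ and $y$ of the others, and factor $U_s=U'U''$ accordingly. By Weissler's theorem \cite{Weissler}, the Poisson kernel of radius $\rho$ is a contraction from $L^2$ to $L^{1+\rho^{-2}}$ on the circle. This property tensorizes. All the rates in $U''$ are at least $s_k$, so $(U'')^{1/2}$ is a contraction from $L^2$ to $L^{2+s_k}$. On the range of $1-\Pi_k$, its norm from $L^2$ to $L^2$ is at most $e^{-s_kn_k/2}$. Hence for every $x$,
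\[
 \|f_k(x,\cdot)\|_{2+s_k}^2\le e^{-s_kn_k}\|U'f(x,\cdot)\|_2^2\le e^{-s_kn_k}\,\E\big[\omega(x',y)^{-2}\mid x\big],
\]
where $x'$ is the noisy copy of $x$.

Let $r=2+4/s_k$, so that $\frac12=\frac1{2+s_k}+\frac1r$, and let $\tilde y$ be an independent copy of $y$. Applying H\"older's inequality in $y$ and then Jensen's inequality, we get
\[
 \|f_k\Phi\|_2\le e^{-s_kn_k/2}\Big\|\frac{\Phi(x,\tilde y)}{\omega(x',y)}\Big\|_r
 \le e^{-s_kn_k/2}\Big\|\frac\Phi\omega\Big\|_{2r}\Big\|\frac{\omega(x,\tilde y)}{\omega(x',y)}\Big\|_{2r}.
\]
Lemma~\ref{lem:swap} applies to the last factor with $\sigma\ll j$. Since $j\le r\le6j^2/s$, the right side is at most
\[
 \exp\big(-\tfrac12C_0Bj^4s^{-2}+O(j^4s^{-2})\big)\le e^{-B-j}.
\]
Summing over $k$ completes the proof.
\end{proof}

\subsection{Transfer of upper bounds}

\begin{proposition}\label{prop:up}
There is a constant $C_1\ge1$ with the following property. Let $D$ be a Dirichlet polynomial of length $N$, and let $\cQ$ be a set of primes with $\log p\le e^K$. Suppose that
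\[
 \Phi=\E\big[|D|^2\mid z_p,\ p\in\cQ\big]^{1/2}
\]
is dominated by a weight $\omega$ depending only on the $z_p$ with $p\in\cQ$. If $B\ge1$ and $C_1Be^K\le\log(T/N)$, then for $0<q<q_1\le2$ and $\lambda>0$,
\[
 \PP_T(|D|>\lambda)\ll_{q,q_1}(\|\omega\|_{q_1}/\lambda)^q+e^{-B}.
\]
\end{proposition}

\begin{proof}
By scaling, assume $\lambda=1$. The weight $1+\omega$ dominates both $1$ and $\Phi$. Apply Lemma~\ref{lem:approx} to $f=1/(1+\omega)$, with $s=1$. For the resulting $h$ we have $\one_{|D|>1}\le2|1-h|^2+2|hD|^2$. So \eqref{eq:MV} and Jensen's inequality give
\[
 \PP_T(|D|>1)\ll\E|1-h|^2+\E|h\Phi|^2\ll e^{-B}+\E(1-f)^2+\E f(z')^2\Phi(z)^2 .
\]
Now $f(z')\Phi(z)=(1-f(z'))\,\Phi(z)/\omega(z')$. By \eqref{eq:cross} and H\"older's inequality, the last two terms are $\ll(\E(1-f)^{2q_1/q})^{q/q_1}$. This is at most $\|\omega\|_{q_1}^q$, because $0\le1-f\le\min(1,\omega)$.
\end{proof}

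\subsection{Transfer of lower bounds}

For an $\cF_K$-measurable Dirichlet polynomial $D$, let $D^+$ be the Dirichlet polynomial with $U_1D^+=D$. It is obtained from $D$ by multiplying $z_p$ by $\exp((K-k+2)^{-2})$ for $p\in\cP_k$.

\begin{proposition}\label{prop:low}
For $\varepsilon,c\in(0,1)$ there is $B_0=B_0(A,\varepsilon,c)\ge1$ with the following property. Let $D$ be a Dirichlet polynomial of length $\exp(e^K)$ that is dominated by a weight $\omega$. Suppose that $\|\omega\|_1\le M$, that $\|D^+\|_{5/4}\le M$, and that $B_0e^K\le\Lambda$. Then, with an absolute implied constant,
\[
 \PP_T(|D|<\varepsilon cM)\ll\PP(|D|<cM)+\varepsilon .
\]
\end{proposition}

\begin{proof}
Assume $M=1$, and let $z'$ be the noisy copy attached to $U_s$. Consider the operator $g\mapsto U_1g(z)-U_1g(z')$. Its norm on $L^1$ is at most $2$. It sends distinct characters to orthogonal functions. If $U_1$ multiplies a character by $e^{-u}$, then the image of that character has squared norm $2e^{-2u}(1-e^{-su})\le s$. Interpolating, and taking $g=D^+$, we get
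\[
 \|D(z)-D(z')\|_{5/4}\ll s^{1/5}.
\]

Let $\cA=\{|D|\ge c,\ \omega\le1/\varepsilon\}$, so that $\PP(\cA^c)\le\PP(|D|<c)+\varepsilon$. By \eqref{eq:cross}, the function $\one_\cA(z')(D(z)-D(z'))$ has $L^4$-norm $O(1/\varepsilon)$. We can therefore choose $s=s(A,\varepsilon,c)$ so that its $L^2$-norm is at most $c\varepsilon$. With $f=\one_\cA/D$, Jensen's inequality gives
\[
 \E|1-D\,U_sf|^2\le\E|1-D(z)f(z')|^2\le\PP(\cA^c)+\varepsilon^2 .
\]

We have $|f|\le1/c$ and $|f|\le2/(c\varepsilon(1+\omega))$. Apply Lemma~\ref{lem:approx} to $c\varepsilon f/2$ and the weight $1+\omega$, with $B$ large in terms of $\varepsilon$ and $c$. After rescaling, we obtain a polynomial $h$ of height $\exp(O_{A,\varepsilon,c}(e^K))$ with
\[
 \E|1-hD|^2\ll\PP(\cA^c)+\varepsilon^2,\qquad\E|h|^2\ll c^{-2}.
\]
If $B_0$ is large, the same bounds hold for $\E_T$ by \eqref{eq:MV}. When $|D|<\varepsilon c$, either $|1-hD|\ge1/2$ or $|h|\ge1/(2\varepsilon c)$. The result follows from Chebyshev's inequality.
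\end{proof}

\section{Random Euler products}\label{sec:model}

Call a complex sequence $b=(b_p)$ \emph{admissible} if $|b_p|\le4/3$ and $\sum_p\max(|b_p|-1,0)/p\le10$. Put
\[
 F_k(\tau;b)=\prod_{\log p\le e^k}\prod_\pm\big(1-b_pz_pp^{-1/2\pm i\tau}\big)^{-1},\qquad G_k(b)=\int_\R F_k(\tau;b)w(\tau)\dd\tau,
\]
with $F_{-1}=1$. If $b_p\ll p^{-\delta}$ for some $\delta>0$, the martingale $G_k(b)$ converges in $L^2$ to
\[
 G(b)=\sum_n\frac{a(n)b(n)z(n)}{\sqrt n},
\]
where $b$ is extended completely multiplicatively. Let $\varpi(\tau)=\tau^2(1+\tau^2)^{-6}$. For a compact interval $I\subset(0,\infty)$ of positive length, define $N_k,N_k',N_k^I\ge0$ by
\[
 N_k^2=e^{-k}\!\int_\R|F_k|^2\varpi\dd\tau,\quad
 (N_k')^2=e^{-3k}\!\int_\R|\partial_\tau F_k|^2\varpi\dd\tau,\quad
 (N_k^I)^2=e^{-k}\!\int_I|F_k|^2\dd\tau .
\]
Since $4/3<\sqrt2$, each $|F_k(\tau;b)|$ with $k\le K$ is a weight, with an absolute constant $A$. Hence so is $N_k$. For $y\ge1$ put $\Theta_y(u)=u^2/(u+y)$.

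The following estimates are derived in Appendix~\ref{app} from known results on Gaussian fields.

\begin{proposition}\label{prop:N}
\begin{enumerate}
\item[(a)] For admissible $b$ and $1\le q<\sqrt2$, we have $\|N_k\|_q+\|N_k'\|_q\ll m(e^k)$.
\item[(b)] Suppose that $0<b_p\le1$ and $\sum_{\log p\le e^k}(1-b_p)/p\le10$. Then for $y\ge1$ and $k\ge k_0(y)$,
\[
 \E\log\big(N_k^I/m(e^k)\big)\ge-C_I,\qquad\E\,\Theta_y\big(N_k^I/m(e^k)\big)\gg_Iy^{1-\sqrt2}.
\]
\end{enumerate}
\end{proposition}

Write $g_k(u)=\int F_k(\tau;b)w(\tau)e^{i\tau u}\dd\tau$. This function is even. By Plancherel's theorem and \eqref{eq:w},
\begin{equation}\label{eq:planch}
 \int_\R\big(|g_k|^2+|g_k'|^2\big)\dd u\ll e^kN_k^2 .
\end{equation}
Conditionally on $\cF_k$, we expand $G(b)$, or $G_l(b)$ with $l>k$, in the remaining variables. The coefficient of $z(n)$ is
\begin{equation}\label{eq:coef}
 \frac{b(n)}{\sqrt n}\sum_{n_1n_2=n}g_k\Big(\log\frac{n_1}{n_2}\Big).
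\end{equation}

\subsection{Upper bounds in the model}

\begin{lemma}\label{lem:dom}
Let $0<\delta\le1$, $1<q<\sqrt2$ and $0\ne\kappa\in L^1(\R)$. Let $b$ be admissible, with $|b_p|\le4p^{-\delta}$ for $\log p\le e^K$. Then
\[
 \int_\R G_K(b_pp^{-iv})\kappa(v)\dd v
\]
is dominated by a weight $\omega$ with $\|\omega\|_q\ll\|\kappa\|_1m(1/\delta)$. The constant $A$ depends only on $q$ and $\psi$.
\end{lemma}

By H\"older's inequality and a slightly larger choice of $q$, the integral itself has $L^q$-norm $O(\|\kappa\|_1m(1/\delta))$. In the same way $\|G(b)\|_q\ll m(1/\delta)$ if $|b_p|\le4p^{-\delta}$ for all $p$.

\begin{proof}
Let $\Delta_k=G_k(b)-G_{k-1}(b)$. We apply \eqref{eq:HL} conditionally, use Cauchy--Schwarz in \eqref{eq:coef}, and note that $d_l(n)d_2(n)\le d_{2l}(n_1)d_{2l}(n_2)$ when $n=n_1n_2$. This gives
\[
 \E\big[|\Delta_k|^{2l}\mid\cF_{k-1}\big]^{1/l}\le\sum_{n_1n_2>1}\frac{d_{2l}(n_1)d_{2l}(n_2)|b(n_1n_2)|^2}{n_1n_2}\Big|g_{k-1}\Big(\log\frac{n_1}{n_2}\Big)\Big|^2,
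\]
where all prime factors of $n_1n_2$ lie in $\cP_k$. Take one prime $p$ out of $n_1$ or $n_2$, at the cost of a factor $2l|b_p|^2/p$, and sum over it first. By Chebyshev's estimate and \eqref{eq:planch}, uniformly in $u$,
\[
 \sum_{p\in\cP_k}\frac{|g_{k-1}(u\pm\log p)|^2}{p}\ll e^{-k}\sum_{i\in\mathbb Z}\sup_{[i,i+1]}|g_{k-1}|^2\ll N_{k-1}^2 .
\]
The remaining sums are at most $\prod_{p\in\cP_k}(1-|b_p|^2/p)^{-4l}\le e^{Cl}$. Therefore
\[
 \|\Delta_k/N_{k-1}\|_r\le e^{Cr}\exp(-\delta e^{k-1})\qquad(r\ge1).
\]
It follows that $G_K(b)$ is dominated by the weight
\[
 \omega_0=1+\sum_{k=0}^K\big(1+|k-\log(1/\delta)|\big)^2\exp(-\delta e^{k-1})\,N_{k-1}.
\]
By Proposition~\ref{prop:N}(a) and \eqref{eq:m}, $\|\omega_0\|_q\ll m(1/\delta)$.

Let $\omega_v$ be the corresponding weight for $(b_pp^{-iv})$. We may assume that $\|\kappa\|_1=1$, and we put $\omega=(\int\omega_v^q|\kappa(v)|\dd v)^{1/q}$. Then $\|\omega\|_q\ll m(1/\delta)$. If $q'$ is the conjugate exponent, H\"older's inequality bounds the integral in the lemma by
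\[
 \omega\cdot\Big(\int\big|G_K(b_pp^{-iv})/\omega_v\big|^{q'}|\kappa(v)|\dd v\Big)^{1/q'}.
\]
By Minkowski's inequality, the second factor has $L^r$-norm at most $e^{Cr}$ for $r\ge q'$.
\end{proof}

\subsection{Lower bounds in the model}

\begin{lemma}\label{lem:modlow}
Suppose that $w\not\equiv0$. Let $b_p=r_pp^{-\delta}$, where $1/2\le r_p\le1$ and $\sum_p(1-r_p)/p\le5$. Put $M=m(1/\delta)$.
\begin{enumerate}
\item[(a)] For every $\varepsilon>0$ there is $c>0$ such that $\PP(|G(b)|<cM)\le\varepsilon$ for all small $\delta$.
\item[(b)] For $\eta>0$, $y\ge y_0(\eta)$ and $\delta\le\delta_0(\eta,y)$, we have $\E\,\Theta_y(|G(b)|/M)\ge y^{1-\sqrt2-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an interval $I$ on which $w$ has no zero. Let $H\ge7$, and choose $\ell=e^k$ with $1/e<\delta H\ell\le1$. We take $\delta$ so small that $\ell\ge H$. Let $S^2$ be the sum of the squared moduli of the coefficients \eqref{eq:coef} over those $n$ that have one or two prime factors, counted with multiplicity. By \eqref{eq:HL},
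\begin{equation}\label{eq:GS}
 \E\big[|G(b)|^{2/l}\mid\cF_k\big]\ge(S/l)^{2/l}\qquad(l\ge1).
\end{equation}
We claim that
\begin{equation}\label{eq:NS}
 N_k^I\ll\sqrt H\,S+(N_k+N_k')/H .
\end{equation}

Write $g=g_k$. By Plancherel's theorem, $(N_k^I)^2\ll\ell^{-1}\int_0^\infty|g|^2$. For $\ell\le\ell_1<\ell_2$, the prime number theorem and \eqref{eq:planch} give, uniformly in $x$,
\begin{equation}\label{eq:PNT}
 \sum_{\ell_1<\log p\le\ell_2}\frac{|g(x+\log p)|^2}{p}=\int_{\ell_1}^{\ell_2}|g(x+u)|^2\frac{\mathrm du}{u}+O(\ell^{-3}N_k^2).
\end{equation}
Also $b_p\gg1$ for $\log p\le H\ell$. The coefficient at a prime $p$ is $2b_pg(\log p)/\sqrt p$, so
\[
 \frac1\ell\int_\ell^{H\ell}|g|^2\ll H(S^2+\ell^{-3}N_k^2).
\]
The coefficient at a product of distinct primes $p,p'$ is
\[
 2b_pb_{p'}(pp')^{-1/2}\big(g(\log(pp'))+g(\log(p/p'))\big).
\]
Sum its squared modulus over $2\ell<\log p'\le3\ell$ and $0<\log(p/p')\le\ell$. The triangle inequality and \eqref{eq:PNT} give
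\[
 \frac1\ell\int_0^\ell|g|^2\ll S^2+\frac1\ell\int_{4\ell}^{7\ell}|g|^2+\ell^{-3}N_k^2\ll H(S^2+\ell^{-3}N_k^2).
\]
Finally,
\[
 \frac1\ell\int_{H\ell}^\infty|g|^2\ll H^{-2}\ell^{-3}\int|\partial_\tau(F_kw)|^2\ll H^{-2}(N_k+N_k')^2 .
\]
This proves \eqref{eq:NS}.

(a) Since $N_k^I\ll N_k$, Proposition~\ref{prop:N} gives $\E|\log(N_k^I/m(\ell))|\ll1$. Take $H$ large in terms of $\varepsilon$. Then \eqref{eq:NS} and Proposition~\ref{prop:N}(a) give $\PP(S\ge c_1M)\ge1-\varepsilon$ for some $c_1=c_1(\varepsilon)>0$. By \eqref{eq:GS},
\[
 \E|G(b)/M|^{2/l}\ge(1-\varepsilon)(c_1/l)^{2/l}\ge1-2\varepsilon
\]
for $l$ large in terms of $\varepsilon$. Since $\E|G(b)|\ll M$, the claim follows from \eqref{eq:smallq}.

(b) The function $\Theta_y$ is increasing and convex. It satisfies $\Theta_y(Cu)\le C^2\Theta_y(u)$ for $C\ge1$, and $\Theta_y(u)\le u^qy^{1-q}$ for $1\le q\le2$. So \eqref{eq:NS} and Proposition~\ref{prop:N} give, for $1\le q<\sqrt2$,
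\[
 y^{1-\sqrt2}\ll H\,\E\,\Theta_y(S/m(\ell))+H^{-q}y^{1-q}.
\]
Take $H=y^{\eta/4}$, and take $q$ so close to $\sqrt2$ that the last term is negligible. Since $M\ll Hm(\ell)$, we get $\E\,\Theta_y(S/M)\gg y^{1-\sqrt2-3\eta/4}$. Now apply \eqref{eq:GS} with $l=2$ and Jensen's inequality.
\end{proof}

\section{Upper bounds}\label{sec:upper}

In this section $\delta=1/\Lambda$. Put $\chi_{-1}=0$, and write $D_w=\sum_{j=0}^JD_j$, where $D_j$ has the cutoff $\chi_j-\chi_{j-1}$. Let $Y_j=e^{-j}\Lambda\ge\Lambda^{4/5}$. Then $D_j$ has length $Te^{-Y_j/4}$. By Fourier inversion,
\begin{equation}\label{eq:kappa}
 e^{\delta u}(\chi_j-\chi_{j-1})(u)=\int_\R\kappa_j(v)e^{-ivu}\dd v\quad(u\ge0),\qquad\kappa_j(v)\ll\frac{Y_j}{(1+Y_j|v|)^{10}}.
\end{equation}
(For $j=0$ we first cut the function off smoothly on $[-\Lambda,0]$.) Hence $D_j=\int G(p^{-\delta-iv})\kappa_j(v)\dd v$. Each $D_j$ will be conditioned on as many primes as its length allows, so that no off-diagonal terms occur.

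\subsection{The conditional variance}

\begin{lemma}\label{lem:var}
Let $0\le j\le J$, $1<q<\sqrt2$ and $\Lambda^{3/4}\le\ell=e^K\le Y_j$. Then $\E[|D_j|^2\mid\cF_K]^{1/2}$ is dominated by a weight $\omega$ with
\[
 \|\omega\|_q\ll(1+j)(Y_j/\ell)^{1/2}m(\ell).
\]
\end{lemma}

\begin{proof}
The conditional mean of $D_j$ is covered by Lemma~\ref{lem:dom}, applied with $1/\ell$ in place of $\delta$. It remains to bound the conditional variance. Put $f_v(\tau)=F_K(\tau;p^{-\delta-iv})w(\tau)$, and let $N(v)$ be the value of $N_K$ for $b_p=p^{-\delta-iv}$. Then
\[
 \Var(D_j\mid\cF_K)=\iint\kappa_j(v)\overline{\kappa_j(v')}\,\mathcal B(v,v')\dd v\dd v',
\]
where, with $u=v-v'$,
\[
 \mathcal B(v,v')=\iint f_v(\tau)\overline{f_{v'}(\tau')}\,(\mathcal Z-1)\dd\tau\dd\tau',\qquad
 \mathcal Z=\sum_{p\mid n\Rightarrow\log p>\ell}\frac{\lambda_\tau(n)\lambda_{\tau'}(n)}{n^{1+2\delta+iu}}.
\]

For $\Re s>0$, the prime number theorem gives
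\[
 \sum_{\log p>\ell}p^{-1-s}=\int_1^\infty e^{-\ell sx}\frac{\mathrm dx}{x}+O\big((1+|s|)e^{-c\sqrt\ell}\big).
\]
The exponential of this integral is $1+\int_1^\infty\beta(x)e^{-\ell sx}\dd x$, where $\beta$ is Buchstab's function \cite[Ch.~III.6]{Ten}. The function $\beta$ is bounded and has bounded variation. Put
\[
 \Psi(y)=\int_1^\infty\beta(x)e^{-\ell(2\delta+iy)x}\dd x\ll\frac1{\ell(\delta+|y|)}.
\]
By the Euler factors of \eqref{eq:ram},
\[
 \mathcal Z=\prod_{\pm,\pm}\big(1+\Psi(u\pm\tau\pm\tau')\big)+O\big((1+|u|+|\tau|+|\tau'|)\Lambda^{-100}\big).
\]
(If $|u|+|\tau|+|\tau'|>\Lambda^{200}$, this follows from the trivial bound $\mathcal Z\ll\Lambda^4$.) The error term contributes $O((1+|u|)\Lambda^{-99}N(v)N(v'))$ to $\mathcal B$. We expand the product, and use $\|f_v\|_{L^2(\R)}^2\ll\ell N(v)^2$. There are three kinds of terms.

\emph{One factor $\Psi$.} Convolution with $\Psi$ is a Fourier multiplier of size $O(1/\ell)$. So these terms contribute $O(N(v)N(v'))$.

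\emph{The products $\Psi(u+y)\Psi(u-y)$ with $y=\tau-\tau'$ or $y=\tau+\tau'$.} Their $L^1$-norm in $y$ is $\ll\ell^{-2}\log(2+|u|/\delta)/(\delta+|u|)$, and we apply Young's inequality.

\emph{All other products.} Each contains two factors whose arguments differ by $\pm2\tau$ or $\pm2\tau'$. The smaller of these two is $\ll\ell^{-1}(|\tau|^{-1}+|\tau'|^{-1})$. Since $\Psi\ll\Lambda/\ell$, the product is
\[
 \ll\frac1\ell\Big(\frac\Lambda\ell\Big)^2\Big(\frac1{|\tau|}+\frac1{|\tau'|}\Big)\sum_{\pm,\pm}|\Psi(u\pm\tau\pm\tau')|.
\]
The zero of $w$ at the origin gives $|w(\tau)|(1+|\tau|^{-1})\ll\varpi(\tau)^{1/2}(1+|\tau|)^{-1}$. Also $\int|\Psi(x+\tau)|(1+|\tau|)^{-1}\dd\tau\ll\ell^{-1}\log\Lambda$, uniformly in $x$. By Schur's test these terms contribute
\[
 \ll\ell^{-3}\Lambda^2(\log\Lambda)N(v)N(v')\ll N(v)N(v').
\]

Altogether,
\[
 \mathcal B(v,v')\ll N(v)N(v')\Big(1+|u|+\frac{\log(2+|u|/\delta)}{\ell(\delta+|u|)}\Big).
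\]
Let $N^\sharp=\sup_v(1+Y_j|v|)^{-2}N(v)$, which is a weight. By \eqref{eq:kappa}, and since $\delta Y_j=e^{-j}$,
\[
 \Var(D_j\mid\cF_K)\ll(1+j)^2(Y_j/\ell)(N^\sharp)^2 .
\]

It suffices to show that $\|N^\sharp\|_q\ll m(\ell)$. The value of $N_K$ at $b_p=p^{-s}$ is subharmonic in $s$. So the supremum of $N(v)$ over an interval of length $1/(10\ell)$ is bounded by a constant times the mean of $N_K$ over the concentric disc of radius $1/(4\ell)$. On this disc, the sequence $(p^{-s})_{\log p\le\ell}$ is admissible. Hence the supremum has $L^q$-norm $O(m(\ell))$ by Proposition~\ref{prop:N}(a). Since $Y_j\ge\ell$, we can sum over the intervals.
\end{proof}

\subsection{The continuous spectrum}

\begin{proposition}\label{prop:Gup}
For $1\le q<\sqrt2$ we have $\|\cG\|_{q,T}\ll m(\Lambda)$.
\end{proposition}

\begin{proof}
Let $q<q_1<q_2<\sqrt2$ and $2\le x\le\Lambda$. For each $j$ put $B=2(j+\log x)$, and take $K$ maximal with $C_1Be^K\le Y_j/4$. Then $e^K\ge\Lambda^{3/4}$ for large $T$. By \eqref{eq:m}, the weight in Lemma~\ref{lem:var} satisfies
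\[
 \|\omega\|_{q_2}\ll(1+j)B^{1/2}e^{-2j/5}m(\Lambda).
\]
Proposition~\ref{prop:up} gives
\[
 \PP_T\big(|D_j|>xe^{-j/10}m(\Lambda)\big)\ll\big(x^{-1}(1+j)B^{1/2}e^{-3j/10}\big)^{q_1}+x^{-2}e^{-2j}.
\]
Summing over $j$, we get $\PP_T(|D_w|>11x\,m(\Lambda))\ll x^{-q_1}\log x$. For $x>\Lambda$, the second moment in Lemma~\ref{lem:AFE} bounds the same probability by $O(x^{-3/2})$. Hence $\|D_w\|_{q,T}\ll m(\Lambda)$, and Lemma~\ref{lem:AFE} completes the proof.
\end{proof}

\subsection{The cuspidal spectrum}

We need a fractional moment bound of the type studied in \cite{RS}, with polynomial dependence on the form. A weak exponent is enough.

\begin{proposition}\label{prop:cusp}
For $t_\phi\le T^{1/100}$ we have $\|L(\frac12+it,\phi)\|_{\sqrt2,T}\ll t_\phi^{O(1)}\Lambda^{0.41}$.
\end{proposition}

\begin{proof}
Take $K$ minimal with $\ell=e^K\ge\Lambda^{3/4}$. Let $\cQ$ be the set of primes with $\log p\le\ell$ and $|\lambda_\phi(p)|\le20$, and put $\sigma=\sum_{p\in\cQ}\lambda_\phi(p)^2p^{-1-2\delta}$. The Satake parameters are at most $p^{7/64}$ in absolute value \cite{Kim}. So higher prime powers contribute only bounded factors to the Euler products below.

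By the Rankin--Selberg method and \cite{HL}, $\sum_{\log n\le\ell}\lambda_\phi(n)^2/n\gg t_\phi^{-O(1)}\ell$. Hence
\[
 \sum_{\log p\le\ell}\lambda_\phi(p)^2p^{-1-2\delta}\ge\log\ell-O(\log t_\phi).
\]
The logarithm of $\zeta(s)L(s,\Sym^2\phi)^2L(s,\Sym^2\phi\times\Sym^2\phi)$ has non-negative coefficients, equal to $\lambda_\phi(p)^4$ at primes. At $s=1+1/\ell$ this product is $\ll t_\phi^{O(1)}\ell^2$; see \cite{Li}. So $\sum_{\log p\le\ell}\lambda_\phi(p)^4/p\le2e\log\ell+O(\log t_\phi)$. Since $2e/400<0.02$, we obtain
\[
 \sigma\ge0.98\log\ell-O(\log t_\phi).
\]

Let $\kappa=\sum_j\kappa_j$, so that $\|\kappa\|_1\ll\log\Lambda$, and let $L_p(x)=(1-\lambda_\phi(p)x+x^2)^{-1}$. By Minkowski's inequality, $\E[|D_\phi|^2\mid z_p,\,p\in\cQ]^{1/2}$ is at most
\[
 \omega=\Big(\prod_{p\notin\cQ}\sum_{i\ge0}\frac{\lambda_\phi(p^i)^2}{p^{i(1+2\delta)}}\Big)^{1/2}\int_\R\prod_{p\in\cQ}\big|L_p(z_pp^{-1/2-\delta-iv})\big|\,|\kappa(v)|\dd v .
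\]
By the choice of $\cQ$, this is a weight with an absolute constant $A$. The product over $p\notin\cQ$ is $\ll t_\phi\Lambda e^{-\sigma}$. For $p\in\cQ$, the moment of order $3/2$ of the local factor is $1+\frac9{16}\lambda_\phi(p)^2p^{-1-2\delta}+O(p^{-3/2})$. Therefore
\[
 \|\omega\|_{3/2}\ll t_\phi\Lambda^{1/2}(\log\Lambda)\,e^{-\sigma/8}\ll t_\phi^{O(1)}\Lambda^{0.41}.
\]
Proposition~\ref{prop:up} with $B=10\log\Lambda$ gives $\PP_T(|D_\phi|>\lambda)\ll(\|\omega\|_{3/2}/\lambda)^{1.45}+\Lambda^{-10}$. We use this for $\lambda\le\Lambda^2$, and we use $\E_T|D_\phi|^2\ll t_\phi\Lambda$ for larger $\lambda$. Integrating, and applying Lemma~\ref{lem:AFE}, gives the result.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Moving off the critical line}

Assume that $w\not\equiv0$. Let
\[
 \cL(s)=\sum_na(n)e^{-n/T^3}n^{-1/2-s}.
\]
This is entire, and it is $O(T^2)$ for $\Re s\ge0$. By Mellin inversion, \eqref{eq:w} and the convexity bound, $\cL(it)=\cG(t)+O(1)$ for $t\in[T/2,4T]$.

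Let $\ell=e^K\le\Lambda$ and $W\ge1$. Below, $W$ and $\Lambda/\ell$ stay bounded as $T\to\infty$. Put $\delta=W/\ell$, $M=m(1/\delta)$ and
\[
 D=\sum_n\frac{a(n)z(n)}{n^{1/2+\delta}}\,\chi\Big(1-\frac{\log n}{\ell}\Big).
\]
This has length $\exp(e^K)$. For $\theta\in\{\frac12,1\}$ and $u\ge0$, Fourier inversion gives
\begin{align*}
 e^{-\theta\delta u}\chi(1-u/\ell)&=\int\kappa^\flat(v)e^{-ivu}\dd v,&\kappa^\flat(v)&\ll\delta^{-1}(1+|v|/\delta)^{-10},\\
 e^{-\theta\delta u}\big(1-\chi(1-u/\ell)\big)&=\int\kappa^\sharp(v)e^{-ivu}\dd v,&\kappa^\sharp(v)&\ll e^{-W/5}\ell(1+\ell|v|)^{-10}.
\end{align*}
Here the first function is cut off smoothly on $[-1/\delta,0]$, and the second is supported in $u\ge\ell/2$.

Take $\theta=1/2$ and apply Lemma~\ref{lem:dom}. For each $1<q<\sqrt2$, the polynomial $D$ is dominated by a weight $\omega$, and
\begin{equation}\label{eq:Dmodel}
 \|\omega\|_q+\|D^+\|_q\ll M,\qquad\|G(p^{-\delta})-D\|_1\ll e^{-W/5}M .
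\end{equation}
For $D^+$ we have used that the sequence $\exp((K-k+2)^{-2})p^{-\delta/2}$, for $p\in\cP_k$ and $k\le K$, is admissible. Taking $\theta=1$ and using Proposition~\ref{prop:Gup}, we get for large $T$
\begin{gather}
 D(t)=\int\cL(it+iv)\kappa^\flat(v)\dd v+O(1),\label{eq:filter}\\
 \E_T|\cL(\delta+it)-D(t)|\ll e^{-W/5}m(\Lambda).\label{eq:offline}
\end{gather}
These implied constants, and the constant $A$, do not depend on $W$ or $\Lambda/\ell$.

\subsection{Small values}

\begin{proposition}\label{prop:small}
We have $\lim_{c\to0}\limsup_{T\to\infty}\PP_T\big(|\cG(t)|<c\,m(\Lambda)\big)=0$.
\end{proposition}

\begin{proof}
Let $\varepsilon>0$ be small. By Lemma~\ref{lem:modlow}(a) there is $c\in(0,1)$ with $\PP(|G(p^{-\delta})|<2cM)\le\varepsilon$ for small $\delta$. By \eqref{eq:Dmodel} and Proposition~\ref{prop:low}, there is $B_0$, independent of $W$, such that
\[
 \PP_T(|D|<\varepsilon cM)\ll\PP(|D|<cM)+\varepsilon\qquad\text{if }B_0e^K\le\Lambda .
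\]
Take $K$ maximal with this property. Then $m(\Lambda)\ll B_0WM$ by \eqref{eq:m}. Now fix $W$ so large that $e^{-W/5}B_0W\le\varepsilon^2c$. By \eqref{eq:Dmodel}, \eqref{eq:offline} and Markov's inequality,
\[
 \PP_T\big(|\cL(\delta+it)|<c'm(\Lambda)\big)\ll\varepsilon
\]
for some $c'=c'(\varepsilon)>0$ and all large $T$.

Let $0<q<1/5$. The function $|\cL|^q$ is bounded and subharmonic in $\Re s\ge0$, so
\[
 |\cL(\delta+it)|^q\le\frac1\pi\int_\R\frac{\delta\,|\cL(it')|^q}{\delta^2+(t-t')^2}\dd t'.
\]
Integrate over $T+\sqrt T\le t\le2T-\sqrt T$. For such $t$, the range $t'\notin[T,2T]$ contributes $O(T^{2q-1/2})$ to the right side. Hence
\[
 \E_T|\cG/m(\Lambda)|^q\ge(1-O(\varepsilon))(c')^q-o(1).
\]
For $q$ small in terms of $\varepsilon$, this is at least $1-O(\varepsilon)$. Since $\E_T|\cG|\ll m(\Lambda)$, the proposition follows from \eqref{eq:smallq}.
\end{proof}

\subsection{Large values}

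\begin{proposition}\label{prop:tail}
For $q>\sqrt2$, every limit law of $|\cG(t)|/m(\Lambda)$ under $\PP_T$ has infinite moment of order $q$.
\end{proposition}

\begin{proof}
Suppose that, along some sequence $T\to\infty$, the limit law has a finite moment of order $q\in(\sqrt2,2)$. Fix $0<\eta<(q-\sqrt2)/4$, and then fix a large $x$. Implied constants do not depend on $x$, and $T$ is large in terms of $x$. Put $B=W=100\log x$. Take $K$ maximal with $C_2Be^K\le\Lambda$, where $C_2$ is a large constant. Then $m(\Lambda)\ll M\log x$ by \eqref{eq:m}. We use \eqref{eq:Dmodel} with the exponent $q_0=\sqrt2-\eta/10$, and we divide $D$ and $\omega$ by $M$ for the rest of the proof.

By Proposition~\ref{prop:Gup}, $\cG/m(\Lambda)$ is uniformly integrable. Truncating it at a slowly growing height, we can write it on $[T,2T]$ as a function bounded in $L^q(\PP_T)$ plus a function tending to $0$ in $L^1(\PP_T)$. Insert this in \eqref{eq:filter}. The range $t+v\notin[T,2T]$ is negligible in $L^1$, because $\kappa^\flat$ concentrates at $0$. We get $D=D'+D''$ with $\|D'\|_{q,T}\ll\log x$ and $\|D''\|_{1,T}=o(1)$. Consequently
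\begin{equation}\label{eq:trunc}
 \|\min(|D|,x)\|_{2,T}\ll x^{1-q/2}\log x .
\end{equation}

We now construct a polynomial that correlates with $D$ too well for \eqref{eq:trunc} to hold. Put
\[
 \tilde D=U_1D,\qquad\cA=\{|\tilde D|\le x,\ \omega\le x\},\qquad f=\tilde D\one_\cA,\qquad\cE=\E|f|^2 .
\]
We have $U_1G(p^{-\delta})=G(b)$, with $b$ as in Lemma~\ref{lem:modlow}. By \eqref{eq:Dmodel}, $\|\tilde D-G(b)/M\|_1\ll x^{-20}$. Let $y=x^{1-\eta}$. Since $\Theta_y$ is $1$-Lipschitz, Lemma~\ref{lem:modlow}(b) gives
\[
 \E\,\Theta_y(|\tilde D|)\gg y^{1-\sqrt2-\eta/10}\ge x^{1-\sqrt2+3\eta/10}.
\]
On the other hand, $\E|\tilde D|\one_{\cA^c}\ll x^{1-q_0}=x^{1-\sqrt2+\eta/10}$. Using $\Theta_y(u)\le\min(u,u^2/y)$, we deduce that
\begin{equation}\label{eq:E}
 \cE\ge y\,\E\,\Theta_y(|\tilde D|)\one_\cA\ge x^{2-\sqrt2-\eta}\ge1 .
\end{equation}

We have $|f|\le2x^2/(1+\omega)$. So Lemma~\ref{lem:approx} gives a polynomial $h$ of height $\exp(O(Be^K))$ with $\|(U_1f-h)(1+|D|)\|_2\le1/x$. Since $U_1$ is a self-adjoint contraction,
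\[
 \E D\bar h=\cE+O(1/x),\qquad\|h\|_2\ll\cE^{1/2}.
\]
By \eqref{eq:cross}, H\"older's inequality and $|f|\le x$,
\[
 \|hD\|_2\le1+\|D(z)f(z')\|_2\ll1+x\|f\|_{2+\eta}\ll x^{1+\eta}\cE^{1/2}.
\]
If $C_2$ is large, \eqref{eq:MV} applies with $NH^2\le\sqrt T$. So these estimates also hold for $\E_T$; for the first we use polarization and $\|D\|_2\ll\Lambda$. Now $|D|\le\min(|D|,x)(1+|D|/x)$. By Cauchy--Schwarz and \eqref{eq:trunc},
\[
 \cE\ll\E_T|Dh|\ll x^{1-q/2+\eta}(\log x)\,\cE^{1/2}.
\]
Thus $\cE\ll x^{2-q+2\eta}\log^2x$. For large $x$ this contradicts \eqref{eq:E}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:gauss}}

For every real $r$ we have $\E_T|\zeta(1+2it)|^r\ll_r1$; see for example \cite{GS}. So the factor $\varrho$ in Lemma~\ref{lem:RS} and its reciprocal have bounded moments of all orders. By Proposition~\ref{prop:cusp} and Minkowski's inequality,
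\begin{equation}\label{eq:R}
 \|R\|_{\sqrt2,T}\ll\Lambda^{0.41}=o(m(\Lambda)).
\end{equation}

Let $\psi$ be non-cuspidal. The upper bound in Theorem~\ref{thm:main}(i) follows from Lemma~\ref{lem:RS}, Proposition~\ref{prop:Gup}, \eqref{eq:R} and H\"older's inequality. Together with Proposition~\ref{prop:small}, this gives (ii), which in turn gives the lower bound in (i).

For (iii), pass to a subsequence along which the pair $(|\varrho(t)|,|\cG(2t)|/m(\Lambda))$ converges in law. If $\nu$ had a finite moment of order $q>\sqrt2$, then by H\"older's inequality the limit of the second coordinate would have finite moments of all orders less than $q$. This contradicts Proposition~\ref{prop:tail}, and Theorem~\ref{thm:main} is proved.

Suppose that sequences as in Theorem~\ref{thm:gauss}(a) exist. Along a subsequence, $Z_{T_n}$ converges to a law $\nu$. This law has infinite variance, so it is not a point mass. By the convergence of types theorem $\nu$ is Gaussian, which is a contradiction. If $\psi$ is cuspidal, then $\cG=0$ and $M_t(\psi)=0$, so (b) follows from \eqref{eq:R}. The last assertion of Theorem~\ref{thm:gauss} follows from (b) and Theorem~\ref{thm:main}(i). \qed

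\appendix

\section{Log-correlated fields}\label{app}

Here we prove Proposition~\ref{prop:N}. We use three known results.

\begin{enumerate}
\item[(K)] (Kahane \cite{Kahane}.) Let $(X_i)$ and $(Y_i)$ be finite centred Gaussian families with $\E X_iX_j\le\E Y_iY_j$ for all $i,j$. Then for $c_i\ge0$ and $0<\theta<1$,
\[
 \E\Big(\sum c_ie^{2Y_i-2\E Y_i^2}\Big)^\theta\le\E\Big(\sum c_ie^{2X_i-2\E X_i^2}\Big)^\theta .
\]
\item[(M)] (Madaule \cite[Proposition 2.1]{Madaule}.) Let $X_1,\dots,X_{2^n}$ be generation $n\ge1$ of the binary branching random walk with independent centred Gaussian steps of variance $\log2$. Then for $0<\theta<1/\sqrt2$,
\[
 \E\Big(\sum e^{2X_i}\Big)^\theta\ll_\theta\big(2^{2\sqrt2\,n}\,n^{-3/\sqrt2}\big)^\theta .
\]
Indeed, the walk $V_i=2n\log2-\sqrt2X_i$ is in the boundary case. The cited bound is $\PP(n^{3\beta/2}\sum e^{-\beta V_i}\ge e^{\beta x})\ll(1+x)e^{-x}$ for $x\ge1$, and we take $\beta=\sqrt2$.
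\item[(D)] (Ding--Roy--Zeitouni \cite[Theorem 1.2 and Lemma 2.2]{DRZ}.) Let $X_0,\dots,X_{n-1}$ be a centred Gaussian family with $\E X_iX_j=\log n-\log\max(|i-j|,1)+O(1)$. Put $X^*=\max X_i-\sqrt2\log n+\frac3{2\sqrt2}\log\log n$. Then $\E X^*=O(1)$, and $\PP(X^*>x)\gg e^{-\sqrt2x}$ for $x\ge1$ and $n\ge n_0(x)$.
\end{enumerate}

\subsection{Reduction to a Gaussian field}

By rotation invariance we may assume that $b_p\ge0$. In part (a) we may also replace $b_p$ by $\max(b_p,1)$, since $N_k^q$ and $(N_k')^q$ are subharmonic in each $b_pz_p$. So in both parts we may assume that
\begin{equation}\label{eq:b}
 \sum_{\log p\le e^k}|b_p-1|/p\le10 .
\end{equation}
By Cauchy's formula and Minkowski's inequality, the bound for $N_k'$ follows from the bound for $N_k$ with $F_k(\tau)$ replaced by $F_k(\tau+\alpha)$, uniformly for complex $|\alpha|\le e^{-k}/100$. We allow such a shift in (a), and take $\alpha=0$ in (b).

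We have $\log|F_k(\tau+\alpha)|=\sum_pY_p(\tau)$. The $Y_p$ are independent and centred, and
\[
 Y_p(\tau)=\Re\big(c_p(\tau)z_p\big)+O(1/p),\qquad c_p(\tau)=2b_pp^{-1/2}\cos((\tau+\alpha)\log p).
\]
We use Lindeberg's method to replace $Y_p$ by $\Re(c_p(\tau)\gamma_p)$, where the $\gamma_p$ are independent standard complex Gaussians.

For a finite measure $\nu$ put $\rho(Y)=\frac12\log\int e^{2Y}\dd\nu$. The derivative of $\rho$ of order $i\le3$ in a direction $U$ is $O(\|U\|_\infty^i)$. Let $\mathcal H(Y)=H(\rho(Y))$, where $H>0$ and $H^{(i)}\ll H$ for $i\le3$. Then
\[
 \mathcal H(Y+U)=\mathcal H(Y)+\mathcal H'(Y)U+\tfrac12\mathcal H''(Y)(U,U)+O\big(\mathcal H(Y)\|U\|_\infty^3e^{C\|U\|_\infty}\big).
\]
The quadratic term is the integral of $U(\tau)U(\tau')$ against a signed measure of total variation $O(\mathcal H(Y))$. The two choices for the summand at $p$ are centred, and their covariances agree up to $O(p^{-3/2})$. Also $\mathcal H(Y+U)=\mathcal H(Y)e^{O(\|U\|_\infty)}$. So each replacement multiplies $\E\mathcal H$ by $\exp(O(p^{-3/2}))$, and all of them together change it by a bounded factor.

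This applies to $H(\rho)=e^{q\rho}$, and to $H(\rho)=\Theta_y(e^\rho)$ uniformly in $y$. The same expansion shows that $\E\rho$ changes by $O(1)$. It is therefore enough to treat the Gaussian field $Y(\tau)=\sum_p\Re(c_p(\tau)\gamma_p)$. By \eqref{eq:b},
\[
 \E Y(\tau)Y(\tau')=\vartheta(\tau-\tau')+\vartheta(\tau+\tau')+O(1),
\]
where
\[
 \vartheta(x)=\sum_{\log p\le e^k}\frac{\cos(x\log p)}{p}=\log|\zeta(1+e^{-k}+ix)|+O(1).
\]
Thus $\vartheta(x)=-\log\max(|x|,e^{-k})+O(1)$ for $|x|\le2$, and $\vartheta(x)\ll\log\log(10+|x|)$ for $|x|\ge2$.

\subsection{Proof of (a)}

We may assume $k\ge1$. Consider $\tau\in[i,i+1]$ with $i\in\mathbb Z$. The factor $\tau^2$ in $\varpi$ cancels the growth of $e^{2\vartheta(2\tau)}$ near $0$, so
\[
 \varpi(\tau)e^{2\E Y(\tau)^2}\ll e^{2k}(1+|i|)^{-9}.
\]
Let $n=\lfloor k/\log2\rfloor$. View the walk in (M) as a field $X$ on $[i,i+1]$ that is constant on dyadic intervals of length $2^{-n}$. Its covariance is at most $-\log\max(|\tau-\tau'|,e^{-k})$. This is at most the covariance of $Y+\gamma$, where $\gamma$ is a single independent Gaussian of variance $O(\log\log(10+|i|))$. Apply (K) to Riemann sums, and then (M), with $\theta=q/2$. We get
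\begin{align*}
 \E\Big(e^{-k}\int_i^{i+1}e^{2Y}\varpi\dd\tau\Big)^{q/2}
 &\ll(1+|i|)^{-4}\,\E\Big(e^k2^{-3n}\sum_je^{2X_j}\Big)^{q/2}\\
 &\ll(1+|i|)^{-4}\,m(e^k)^q .
\end{align*}
Since $x\mapsto x^{q/2}$ is subadditive, summing over $i$ proves (a).

\subsection{Proof of (b)}

Let $n=\lceil e^k\rceil$, and let $\tau_0$ be the left endpoint of $I$. For $u\in[0,1]$, the variables $X_i=Y(\tau_0+(i+u)|I|/n)$ satisfy the hypothesis of (D), uniformly in $u$. Let $X_u^*$ be their centred maximum. Keeping only the largest term of each Riemann sum, we get
\[
 \frac{e^{-k}}{m(e^k)^2}\int_Ie^{2Y}\dd\tau\gg\int_0^1e^{2X_u^*}\dd u .
\]
The functions $\log v$ and $\Theta_y(\sqrt v)$ are increasing and concave in $v$. By Jensen's inequality, it suffices to bound $\E X_u^*$ and $\E\,\Theta_y(e^{X_u^*})$ from below. By (D), $\E X_u^*\ge-C$ and
\[
 \E\,\Theta_y(e^{X_u^*})\gg y\,\PP(X_u^*>1+\log y)\gg y^{1-\sqrt2}.
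\]
This completes the proof of Proposition~\ref{prop:N}. \qed

\end{document}
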